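\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bk}{\mathbf k}
\newcommand{\bm}{\mathbf m}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\bth}{\boldsymbol\theta}
\newcommand{\bga}{\boldsymbol\gamma}
\newcommand{\boldeta}{\boldsymbol\eta}
\newcommand{\CS}{\mathcal S}
\newcommand{\CO}{\mathcal O}
\newcommand{\GA}{\mathfrak A}
\newcommand{\GU}{\mathfrak U}
\newcommand{\lu}{\langle}
\newcommand{\ru}{\rangle}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\Gd}{\Gamma^{\dagger}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
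\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A short proof of the Bethe--Sommerfeld conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Parnovski's theorem that the spectrum of $-\Delta+V$
in $\R^d$, $d\ge2$, contains a half-line whenever $V$ is smooth and periodic.
The proof uses neither resonance zones nor asymptotics of individual
eigenvalues, and it yields a larger overlap of the spectral bands.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a smooth real function on $\R^d$, $d\ge2$, periodic with respect to
an arbitrary lattice. The Bethe--Sommerfeld conjecture asserts that the operator
\begin{equation}\label{H}
H=-\Delta+V(\bx)
\end{equation}
has at most finitely many spectral gaps. The case $d=2$ is due to V.~Popov and
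M.~Skriganov \cite{PoS} and to B.~Dahlberg and E.~Trubowitz \cite{DT}.
Skriganov \cite{S1}, \cite{S2} settled the case $d=3$ and that of rational
lattices, B.~Helffer and A.~Mohamed \cite{HM} the case $d=4$, and
Yu.~Karpeshina \cite{Kar} treated singular potentials for $d=3$. The general
case was proved by L.~Parnovski \cite{P}; for the approach of O.~Veliev see
\cite{V}. Our aim is to give a much simpler proof of the main theorem of \cite{P}.

The proof in \cite{P}, like its extensions \cite{BP}, \cite{PS3}, \cite{I2} to
more general operators, divides the momentum space into a hierarchy of resonance
zones and reduces the operator separately in each zone. It then compares volumes
of intersections of shifted thin layers in order to find a simple eigenvalue
which crosses the given energy. None of these steps occurs below. Apart from
standard spectral theory, including the Floquet--Bloch decomposition, the only
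result we quote is the asymptotic formula for the Fourier transform of a ball.

Several of our ingredients have predecessors. The idea of detecting the overlap
of bands through a non-zero Fourier coefficient of the eigenvalue counting
function comes from \cite{DT}. It was developed in \cite{HM}, \cite{PS1},
\cite{PS2}, where for the operator \eqref{H} it reached $d\le4$.
Lemma \ref{period} and the use of finite differences in its proof follow
L.~Parnovski and A.~Sobolev \cite{PS2}. Lemma \ref{layer} is a variant of the
Granville--Spencer--Bourgain lemma on clusters of lattice points; see \cite{B},
and \cite{BM} for arbitrary lattices. The proof of Lemma \ref{finite} combines a
weighted estimate of Combes--Thomas type \cite{CT} with the decoupling of a
resolvent familiar from multiscale analysis \cite{FS}. The work closest to
our analytic part is that of V.~Ivrii \cite{I1}. He observed that the momentum is
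almost conserved for polynomially long times, and used this to derive expansions
of the spectral function of the kind obtained by L.~Parnovski and R.~Shterenberg
\cite{PSh}. Both of these papers rely on resonance zones and a gauge transform.
What we add is a direct proof of the long-time estimate, and the observation that
it makes the method of \cite{DT} work in every dimension.

The argument also gives better bounds for the multiplicity of overlapping $m(\la)$
and the overlapping function $\zeta(\la)$, defined in section 2. It is shown in
\cite{P} that $m(\la)\ge1$ and $\zeta(\la)\gg\la^{(1-d)/2}$ for large $\la$.
We obtain
\begin{equation}\label{bounds}
m(\la)\gg\la^{\frac{d-1}{4}-\ep},\qquad \zeta(\la)\gg\la^{\frac{3-d}{4}-\ep}
\end{equation}
for every $\ep>0$, and with $\ep=0$ unless $d\equiv1\pmod 4$. These are the
exponents previously known for $d\le4$. As far as we know, for general lattices
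and $d\ge5$ the bounds \eqref{bounds} are new.

Let us describe the proof informally. Suppose that no band contains the interval
$[\la-\de,\la+\de]$, where $\la=\rho^2$. Then the number of eigenvalues below $\la$
does not depend on the quasi-momentum, up to an error bounded by the number of
eigenvalues in this interval. We show that the average of this error is
$O(\de\rho^{d-2})$, so all non-constant Fourier coefficients of the counting
function obey the same bound. For $V=0$, however, a suitably chosen coefficient has
size about $\rho^{(d-1)/2}$. We get a contradiction for $\de$ below
$\rho^{(3-d)/2}$, provided that $V$ changes this coefficient only a little.

To estimate the change, we express it through the amplitude with which a plane
wave of momentum $\bxi$ returns to itself after a time $t$. For each energy, the
momenta of nearly that energy avoid some thick spherical layer centred at $\bxi$,
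of radius at most $\rho^{1/2}$, and the wave can hardly cross this layer.
Hence we may discard all momenta at distance greater than $\rho^{1/2}$ from
$\bxi$. What remains, after subtracting $|\bxi|^2$, is a finite Hermitian matrix
whose dependence on $\bxi$ is affine. Its exponential is smooth in $\bxi$, with
good bounds, no matter how its eigenvalues collide. We can therefore integrate by
parts in $\bxi$ without distinguishing resonant points from non-resonant ones.

Section 2 contains the notation and the main theorem. In section 3 we prove two
facts about lattices, and in section 4 we pass to the finite matrix. The Fourier
coefficients are computed in section 5, and the theorem is proved in section 6.

\section{Preliminaries}

Let $\Ga$ be the lattice of periods of $V$, let
$\Gd=\{\bm\in\R^d:\ \lu\bm,\bga\ru\in2\pi\Z\text{ for all }\bga\in\Ga\}$ be the dual
lattice, and let $\CO^\dagger$ be a cell of $\Gd$. (In \cite{P} the lattice is
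$(2\pi\Z)^d$ and the symbol is an arbitrary positive quadratic form; the two settings
differ by a linear change of variables.) We write
$V(\bx)=\sum_{\bm\in\Gd}\hat V(\bm)e^{i\lu\bm,\bx\ru}$. Since $V$ is smooth,
\[
v_n:=1+\sum_{\bm\in\Gd}(1+|\bm|)^n|\hat V(\bm)|<\infty,\qquad n=0,1,2,\dots
\]
For $\bxi\in\R^d$ the fibre operator $H(\bxi)$ acts in $l^2(\Gd)$ by
\[
(H(\bxi)u)(\bm)=|\bm+\bxi|^2u(\bm)+(Vu)(\bm),\qquad
(Vu)(\bm):=\sum_{\bm'\in\Gd}\hat V(\bm-\bm')u(\bm').
\]
It is self-adjoint and bounded below, and its resolvent is compact. Its eigenvalues
$\la_1(\bxi)\le\la_2(\bxi)\le\dots$ are continuous and $\Gd$-periodic, and
$\la_j(\bxi)\to\infty$ uniformly as $j\to\infty$. The range $\ell_j$ of $\la_j$ is
a compact interval, the $j$th \emph{band}, and the spectrum of $H$ is the union of
the bands; see \cite[Section XIII.16]{RS}. We put
\[
M(\la,\de):=\#\{j:\ [\la-\de,\la+\de]\subset\ell_j\}.
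\]
Then $m(\la):=M(\la,0)$, and $\zeta(\la)$ is the largest $\de$ with $M(\la,\de)\ge1$.

\begin{thm}\label{main}
Let $d\ge2$ and $0<\ep\le1/4$; if $d\not\equiv1\pmod4$, the value $\ep=0$ is allowed
as well. There is $Z>0$ such that for all sufficiently large $\rho$ the interval
\[
\bigl[\rho^2-Z\rho^{\frac{3-d}{2}-\ep},\ \rho^2+Z\rho^{\frac{3-d}{2}-\ep}\bigr]
\]
is contained in each of at least $Z\rho^{\frac{d-1}{2}-\ep}$ bands. In particular,
$\rho^2$ belongs to the spectrum of $H$, and the interval
$[\rho^2-Z\rho^{1-d},\rho^2+Z\rho^{1-d}]$ lies in a single band.
\end{thm}

The last sentence is the main theorem (Theorem 2.1) of \cite{P}. It follows from the
preceding one, since $\frac{3-d}{2}-\ep>1-d$.

Throughout, $\la=\rho^2$ is large. We write $X\ll Y$, $Y\gg X$ or $X=O(Y)$ if
$|X|\le CY$, and $X\asymp Y$ if $Y\ll X\ll Y$. Constants, and the meaning of `large', may
depend on $\Ga$, $V$ and fixed parameters such as $\ep$, $K$, $n$, $N$, but never on
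$\rho$, $r$, $\de$, $t$, $E$, $\bxi$ or $\bga$. By $B(R)$ we denote the closed ball
$\{|\bxi|\le R\}$, by $\{e_{\bm}\}$ the standard basis of $l^2(\Gd)$, and by
$(\cdot,\cdot)$ the inner product in this space.

We need three simple facts. First, if a positive function $w$ on $\Gd$
satisfies $w(\bm)\le(1+|\bm-\bm'|)^nw(\bm')$ for all $\bm,\bm'$, then by Young's inequality
\begin{equation}\label{young}
\|wVu\|\le v_n\|wu\|.
\end{equation}

Second, $H(\bxi)-|\bxi|^2$ is the sum of $V$ and the multiplication by
$|\bm|^2+2\lu\bxi,\bm\ru$. Hence, by \eqref{young},
\[
\|(1+|\bm|)^n(H(\bxi)-|\bxi|^2)u\|\ll(1+|\bxi|)\,\|(1+|\bm|)^{n+2}u\|
\]
for every $n\ge0$. Iterating, we see that the spectral measure $\nu_{\bxi}$ of $H(\bxi)$
at the vector $e_0$, which is a probability measure, satisfies
\begin{equation}\label{moments}
\int(\mu-|\bxi|^2)^{2n}\,d\nu_{\bxi}(\mu)=\|(H(\bxi)-|\bxi|^2)^ne_0\|^2\ll(1+|\bxi|)^{2n}.
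\end{equation}

Third, let $h:\R\to[0,1]$ be continuous and vanish near $+\infty$. For $\bga\in\Ga$
we consider the Fourier coefficient
\[
T_{\bga}(h):=\int_{\CO^\dagger}e^{i\lu\bga,\bk\ru}\tr h(H(\bk))\,d\bk .
\]
The shift by $\bm$ in $l^2(\Gd)$ takes $e_{\bm}$ to $e_0$ and $H(\bk)$ to
$H(\bk+\bm)$, so that $(h(H(\bk))e_{\bm},e_{\bm})=(h(H(\bk+\bm))e_0,e_0)$. Summing over
$\bm$, we obtain the absolutely convergent representation
\begin{equation}\label{unfold}
T_{\bga}(h)=\int_{\R^d}e^{i\lu\bga,\bxi\ru}F_h(\bxi)\,d\bxi,\qquad
F_h(\bxi):=\int h\,d\nu_{\bxi}.
\end{equation}

\section{Lattice points}

The first lemma finds a thick layer free of lattice points with a given energy.
Put $\beta:=(d+2)^{-d-2}$.

\begin{lem}\label{layer}
Fix $K>0$ and let $r$ be large. For any $\bxi\in\R^d$ and $E\in\R$ there is
$L\in[r^\beta,r/3]$ such that the set
\[
\CS:=\{\bm\in\Gd:\ \bigl||\bm+\bxi|^2-E\bigr|\le K\}
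\]
has no points in the layer $L<|\bm|<3L$.
\end{lem}

\begin{proof}
Put $R_0=r^\beta$ and $R_{j+1}=R_j^{d+2}$, so that $R_{d+2}=r$. Let $\GA_j$ be the affine
hull of $\CS\cap B(R_j)$, the empty set being assigned dimension $-1$. The $d+3$
sets $\GA_0\subset\dots\subset\GA_{d+2}$ have only $d+2$ possible dimensions, so
$\GA_j=\GA_{j+1}$ for some $j\le d+1$. Write $R=R_j$. We will show that
\begin{equation}\label{small}
|\bm|\ll R^{d+1}\qquad\text{for all }\bm\in\CS\cap\GA_j.
\end{equation}
Since $\CS\cap B(R^{d+2})\subset\GA_{j+1}=\GA_j$, we can then take $L=R^{d+2}/3$.

We may assume that $\GA_j$ is not empty. Choose affinely independent points
$\bm_0,\dots,\bm_p\in\CS\cap B(R)$ which span $\GA_j$, and put $\bth_i=\bm_i-\bm_0$.
Let $\GU$ be the linear span of $\bth_1,\dots,\bth_p$, and let $\boldeta$ be the
orthogonal projection of $\bm_0+\bxi$ onto $\GU$. If $\bm\in\CS\cap\GA_j$, then
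$\bth:=\bm-\bm_0\in\GU$, and therefore
\begin{equation}\label{difference}
\bigl||\bth|^2+2\lu\boldeta,\bth\ru\bigr|
=\bigl||\bm+\bxi|^2-|\bm_0+\bxi|^2\bigr|\le2K.
\end{equation}
In particular, $|\lu\boldeta,\bth_i\ru|\ll R^2$ for each $i$.

The product $\bth_1\wedge\dots\wedge\bth_p$ is a non-zero element of the fixed lattice
$\bigwedge^p\Gd$, so its norm is $\gg1$. Hence the basis $\{\bth_i^*\}$ of $\GU$ dual to
$\{\bth_i\}$ satisfies
\[
|\bth_i^*|=\frac{|\bigwedge_{l\ne i}\bth_l|}{|\bth_1\wedge\dots\wedge\bth_p|}\ll R^{d-1}.
\]
It follows that $\boldeta=\sum_i\lu\boldeta,\bth_i\ru\bth_i^*$ has length $\ll R^{d+1}$.
Now \eqref{difference} gives $|\bth|^2\le2|\boldeta||\bth|+2K$, which proves \eqref{small}.
\end{proof}

The second lemma will tell us which Fourier coefficient to look at. Put
$\phi:=(d-1)\pi/4$.

\begin{lem}\label{period}
Let $d\ge2$ and fix $\sigma>0$; if $d\not\equiv1\pmod4$, the value $\sigma=0$ is allowed
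as well. For every large $\rho$ there is a non-zero $\bga\in\Ga$ with
\[
|\bga|\ll\rho^\sigma,\qquad|\sin(\rho|\bga|-\phi)|\gg1.
\]
\end{lem}

\begin{proof}
Let $\|s\|_\pi$ be the distance from $s$ to $\pi\Z$. This function is even and subadditive,
and $|\sin s|\gg\|s\|_\pi$. Fix linearly independent $\bga_1,\bga_2\in\Ga$. If
$d\not\equiv1\pmod4$, then
\[
\pi/4\le\|\phi\|_\pi\le\bigl\|2\rho|\bga_1|-\phi\bigr\|_\pi+2\bigl\|\rho|\bga_1|-\phi\bigr\|_\pi,
\]
so one of the vectors $\bga_1$, $2\bga_1$ has the required properties.

Now let $\sigma>0$, and fix an integer $p\ge2$ with $1/(p+1)\le\sigma$. For some real $a$ and
$b\ne0$, and all large $x$, we have the convergent expansion
\[
q(x):=|x\bga_1+\bga_2|=|\bga_1|\sqrt{(x+a)^2+b^2}
=|\bga_1|\Bigl(x+a+\frac{b^2}{2(x+a)}+\dots\Bigr)
\]
in powers of $(x+a)^{-1}$. Thus $|q^{(p)}(x)|\asymp x^{-p-1}$. Put
$n=\lceil C\rho^{1/(p+1)}\rceil$. By the mean value theorem for finite differences,
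\[
D:=\sum_{j=0}^p(-1)^{p-j}\binom pj\bigl(\rho q(n+j)-\phi\bigr)=\rho q^{(p)}(x)
\]
for some $x\in(n,n+p)$. If the constant $C$ is large enough, then $1\ll|D|\le1$, so
$\|D\|_\pi=|D|\gg1$. Consequently $\|\rho q(n+j)-\phi\|_\pi\ge2^{-p}|D|$ for some $j$, and we
take $\bga=(n+j)\bga_1+\bga_2$.
\end{proof}

\section{Reduction to a finite matrix}

Let $\Pi_r$ be the projection in $l^2(\Gd)$ onto the functions supported in $B(r)$, and let
$H_r(\bxi):=\Pi_rH(\bxi)\Pi_r$, regarded as an operator in the range of $\Pi_r$.
Note that $\Pi_r$ does not depend on $\bxi$.

\begin{lem}\label{finite}
Fix $N\in\N$ and let $r$ be large. Then for all $\bxi\in\R^d$ and $t\in\R$
\[
\bigl|(e^{itH(\bxi)}e_0,e_0)-(e^{itH_r(\bxi)}e_0,e_0)\bigr|\ll|t|\,r^{-N}.
\]
\end{lem}

\begin{proof}
We compare the resolvents first. Fix an integer $n\ge N/\beta$. For $z=E+i\eta$ with
$\eta>0$, put
\[
u:=(H(\bxi)-z)^{-1}e_0,\qquad u_r:=(H_r(\bxi)-\bar z)^{-1}e_0,
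\]
and let $G(z):=(u,e_0)$ and $G_r(z):=((H_r(\bxi)-z)^{-1}e_0,e_0)$.

Take $L$ from Lemma \ref{layer} with $K=2v_n$, and consider the bounded weight
\[
w(\bm):=\Bigl(1+\max\bigl\{0,\ L-\bigl||\bm|-2L\bigr|\bigr\}\Bigr)^n.
\]
The maximum here is a non-negative $1$-Lipschitz function of $\bm$, so \eqref{young} applies.
Outside the layer $L<|\bm|<3L$ we have $w=1$. Inside the layer, the equation for $u$ reads
$(|\bm+\bxi|^2-z)u(\bm)=-(Vu)(\bm)$, and so $|u(\bm)|\le|(Vu)(\bm)|/(2v_n)$. Therefore
$\|wu\|\le\|u\|+\frac12\|wu\|$, that is,
\begin{equation}\label{weighted}
\|wu\|\le2\|u\|.
\end{equation}

Put $P:=\Pi_{2L}$. The $(\bm,\bm')$ entry of the commutator $[V,P]$ equals
$\pm\hat V(\bm-\bm')$ if exactly one of the points $\bm,\bm'$ lies in $B(2L)$, and vanishes
otherwise. In the first case $\bigl||\bm'|-2L\bigr|\le|\bm-\bm'|$, which implies
$(1+|\bm-\bm'|)^nw(\bm')\ge L^n$. By Young's inequality and \eqref{weighted},
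\[
\|[V,P]u\|\le L^{-n}v_n\|wu\|\le2v_nr^{-N}\|u\|.
\]
Since $2L\le r$, we have $(H_r(\bxi)-z)Pu=e_0+\Pi_r[V,P]u$. Taking the inner product with
$u_r$, we get $G(z)=G_r(z)+([V,P]u,u_r)$. Hence
\[
|G(z)-G_r(z)|\le2v_nr^{-N}\|u\|\,\|u_r\|.
\]

This bound no longer involves $L$, and we integrate it in $E$. By the spectral theorem,
$\int_\R\|u\|^2\,dE=\int_\R\|u_r\|^2\,dE=\pi/\eta$, so
\[
\frac1\pi\int_\R|G(E+i\eta)-G_r(E+i\eta)|\,dE\le\frac{2v_nr^{-N}}{\eta}.
\]
On the other hand, the formula for the Fourier transform of the Poisson kernel gives
\[
\frac1\pi\int_\R e^{itE}\im G(E+i\eta)\,dE=e^{-\eta|t|}(e^{itH(\bxi)}e_0,e_0),
\]
and the same holds for $G_r$ and $H_r$. For $t\ne0$ it remains to subtract and take
$\eta=1/|t|$. The case $t=0$ is trivial.
\end{proof}

\section{Computation of the Fourier coefficients}

Fix smooth functions $f_1,g_1:\R\to[0,1]$ such that $f_1=1$ on $(-\infty,-1]$, $f_1=0$ on
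$[1,\infty)$, $g_1=1$ on $[-1,1]$ and $g_1=0$ outside $[-2,2]$. From now on
\begin{equation}\label{fg}
\rho^{-d}\le\de\le\rho,\qquad
f(\mu):=f_1\Bigl(\frac{\mu-\la}{\de}\Bigr),\qquad
g(\mu):=g_1\Bigl(\frac{\mu-\la}{\de}\Bigr).
\end{equation}
For $h\in\{f,g\}$ put $W_h(t):=(2\pi)^{-1}\int h'(\mu)e^{-it\mu}\,d\mu$. Scaling, and one
integration by parts in the case of $g$, show that
\begin{equation}\label{W}
\|W_h\|_{L^1}\ll\de^{-1}\le\rho^d,\qquad|W_f(t)|\ll1,\qquad|W_g(t)|\ll\de|t|.
\end{equation}

We use the matrix from section 4 with $r:=\rho^{1/2}$. Put
\[
A(\bxi):=H_r(\bxi)-|\bxi|^2,\qquad
a(t,\bxi):=\frac{(e^{itA(\bxi)}e_0,e_0)-1}{it}.
\]
Fix a smooth function $\chi:\R^d\to[0,1]$ which is supported in $\{1/2\le|\bxi|\le2\}$ and
equals $1$ on $\{3/4\le|\bxi|\le3/2\}$, and define
\[
I_{\bga}(t):=\int_{\R^d}e^{i(\lu\bga,\bxi\ru+t|\bxi|^2)}\chi(\bxi/\rho)\,a(t,\bxi)\,d\bxi.
\]

\begin{lem}\label{amplitude}
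For every multi-index $\alpha$ we have
$|\partial_{\bxi}^\alpha a(t,\bxi)|\le v_0(2r|t|)^{|\alpha|}$.
\end{lem}

\begin{proof}
The Hermitian matrix $A(\bxi)$ is affine in $\bxi$. Its derivative $A_j$ with respect to
$\xi_j$ is the multiplication by $2m_j$, so $\|A_j\|\le2r$. We differentiate Duhamel's formula
\[
\partial_{\xi_j}e^{itA}=it\int_0^1e^{istA}A_je^{i(1-s)tA}\,ds
\]
by Leibniz's rule. Induction on $|\alpha|$ and the binomial theorem then give
$\|\partial_{\bxi}^\alpha e^{itA}\|\le(2r|t|)^{|\alpha|}$. Finally,
\[
a(t,\bxi)=\int_0^1(e^{istA(\bxi)}A(\bxi)e_0,e_0)\,ds,
\]
and the vector $A(\bxi)e_0=\Pi_rVe_0$ is independent of $\bxi$ and has norm at most $v_0$.
\end{proof}

\begin{lem}\label{representation}
For $h\in\{f,g\}$, $\bga\in\Ga$ and any fixed $N$,
\[
T_{\bga}(h)=\int_{\R^d}e^{i\lu\bga,\bxi\ru}h(|\bxi|^2)\,d\bxi
+\int_\R W_h(t)I_{\bga}(t)\,dt+O(\rho^{-N}).
\]
\end{lem}

\begin{proof}
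By \eqref{unfold}, we have to integrate $e^{i\lu\bga,\bxi\ru}(F_h(\bxi)-h(|\bxi|^2))$ over
$\R^d$. We split this integral using $1-\chi(\bxi/\rho)$ and $\chi(\bxi/\rho)$.

If $\chi(\bxi/\rho)\ne1$, then $\bigl||\bxi|^2-\la\bigr|\gg(\rho+|\bxi|)^2$. As $h'$ is supported
in $[\la-2\rho,\la+2\rho]$, we can have $h(\mu)\ne h(|\bxi|^2)$ only if
$\bigl|\mu-|\bxi|^2\bigr|\gg(\rho+|\bxi|)^2$. Chebyshev's inequality and \eqref{moments} now give
$|F_h(\bxi)-h(|\bxi|^2)|\ll(\rho+|\bxi|)^{-2n}$ for every $n$. Thus the first part of the
integral is $O(\rho^{-N})$.

For the second part we use the identity
\[
h(\mu)-h(|\bxi|^2)=\int_\R W_h(t)\,\frac{e^{it\mu}-e^{it|\bxi|^2}}{it}\,dt,
\]
which follows from the Fourier inversion formula for $h'$. The fraction is bounded by
$\bigl|\mu-|\bxi|^2\bigr|$, so by \eqref{moments} we may integrate against $d\nu_{\bxi}(\mu)$
under the integral sign. This replaces $e^{it\mu}$ by $(e^{itH(\bxi)}e_0,e_0)$.
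Lemma \ref{finite} and \eqref{W} then yield
\[
F_h(\bxi)-h(|\bxi|^2)=\int_\R W_h(t)e^{it|\bxi|^2}a(t,\bxi)\,dt+O(\rho^{d}r^{-n})
\]
for every $n$. We take $n\ge2N+4d$, multiply by $e^{i\lu\bga,\bxi\ru}\chi(\bxi/\rho)$ and
integrate in $\bxi$.
\end{proof}

The next lemma says that only times comparable to $|\bga|/\rho$ contribute. This is the
time a free particle needs to travel the distance $|\bga|$.

\begin{lem}\label{oscillatory}
Let $\bga\in\Ga$. For any fixed $N$ we have $I_{\bga}(t)=O(\rho^{-N})$ unless
\begin{equation}\label{times}
\frac{|\bga|}{8\rho}\le|t|\le\frac{1+2|\bga|}{\rho}.
\end{equation}
In the range \eqref{times}, $|I_0(t)|\ll\rho^d$, and $|I_{\bga}(t)|\ll\rho^{d/2}$ if $\bga\ne0$.
\end{lem}

\begin{proof}
Put
\[
\kappa:=\rho^{-1/2}+\rho^{1/2}|t|,\qquad\by=\by(\bxi):=\kappa^{-1}(\bga+2t\bxi),
\]
and note that $\kappa^2\ge4|t|$. We say that a function $b(\bxi)$ supported in
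$\{\rho/2\le|\bxi|\le2\rho\}$ has order $-n$ if
$|\partial^\alpha b|\ll\kappa^{|\alpha|}(1+|\by|)^{-n}$ for each $\alpha$. Since
$\rho^{-1}\le\kappa$ and $r|t|\le\kappa$, Lemma \ref{amplitude} shows that
$\chi(\bxi/\rho)a(t,\bxi)$ has order $0$.

The operator $(1+|\by|^2)^{-1}(1-i\kappa^{-1}\lu\by,\nabla_{\bxi}\ru)$ leaves the exponential
in $I_{\bga}(t)$ unchanged. Its transpose is
\[
b\mapsto\frac{b}{1+|\by|^2}+\frac{i}{\kappa}\dv_{\bxi}\frac{b\,\by}{1+|\by|^2}.
\]
The functions $(1+|\by|^2)^{-1}$ and $\by(1+|\by|^2)^{-1}$, together with all their
$\by$-derivatives, are $O((1+|\by|)^{-1})$. On functions of $\by$ we have
$\kappa^{-1}\nabla_{\bxi}=2t\kappa^{-2}\nabla_{\by}$, and $|2t\kappa^{-2}|\le1$. Therefore the
transpose lowers the order by one, and $n$ integrations by parts give
\begin{equation}\label{parts}
|I_{\bga}(t)|\ll\int_{\rho/2\le|\bxi|\le2\rho}(1+|\by|)^{-n}\,d\bxi.
\end{equation}

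If $|t|>(1+2|\bga|)/\rho$, then on the domain of integration $|\bga+2t\bxi|\ge\rho|t|/2$, while
$\kappa\le2\rho^{1/2}|t|$. If $|t|<|\bga|/(8\rho)$, then $\bga\ne0$, so $|\bga|\gg1$; here
$|\bga+2t\bxi|\ge|\bga|/2$ and $\kappa\ll\rho^{-1/2}|\bga|$. In both cases
$|\by|\gg\rho^{1/2}$, and \eqref{parts} with $n$ large proves the first statement.

The bound for $I_0$ is \eqref{parts} with $n=0$. If $\bga\ne0$ and \eqref{times} holds, then
$\rho|t|\gg1$, so $\kappa\ll\rho^{1/2}|t|$. Taking $n=d+1$ and passing to the variable $\by$ in
\eqref{parts}, we get $|I_{\bga}(t)|\ll(\kappa/|t|)^d\ll\rho^{d/2}$.
\end{proof}

\begin{cor}\label{coefficients}
Under the conditions \eqref{fg} we have $T_0(g)\ll\de\rho^{d-2}$ and, for non-zero $\bga\in\Ga$,
\[
T_{\bga}(f)=\int_{B(\rho)}e^{i\lu\bga,\bxi\ru}\,d\bxi
+O\bigl(\de\rho^{d-2}+|\bga|\rho^{\frac d2-1}\bigr).
\]
\end{cor}

\begin{proof}
We apply Lemma \ref{representation}. The set $\{\bxi:\bigl||\bxi|^2-\la\bigr|\le2\de\}$ has volume
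$O(\de\rho^{d-2})$. Outside this set $g(|\bxi|^2)=0$, and $f(|\bxi|^2)$ is the indicator function
of $B(\rho)$. This accounts for the integrals in $\bxi$. By \eqref{W} and Lemma \ref{oscillatory},
the times outside the range \eqref{times} contribute $O(\rho^{d-N})$. The times in this range
contribute at most a constant multiple of
\[
\int_{|t|\le1/\rho}\de|t|\rho^d\,dt=\de\rho^{d-2}
\]
to $T_0(g)$, and $O(|\bga|\rho^{-1}\rho^{d/2})$ to $T_{\bga}(f)$. Finally,
$\rho^{d-N}\le\de\rho^{d-2}$ if $N\ge d+2$.
\end{proof}

\section{Proof of the Bethe--Sommerfeld conjecture}

It remains to relate the Fourier coefficients to the bands.

\begin{lem}\label{overlap}
For every non-zero $\bga\in\Ga$,
\[
|T_{\bga}(f)|\le\vol(\CO^\dagger)\,M(\la,\de)+T_0(g).
\]
\end{lem}

\begin{proof}
Put $s_j=1$ if $\ell_j\subset(-\infty,\la+\de)$, and $s_j=0$ otherwise. The sum $s:=\sum_js_j$ is
finite and independent of $\bk$, and $|f(\la_j(\bk))-s_j|\le1$ for all $j$. If $\ell_j$ does not
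contain $[\la-\de,\la+\de]$, then we have the better bound
\[
|f(\la_j(\bk))-s_j|\le g(\la_j(\bk)).
\]
Indeed, if $\la_j(\bk)\ge\la+\de$, then $f(\la_j(\bk))=0=s_j$. If $\la_j(\bk)\le\la-\de$, then the
interval $\ell_j$ cannot reach $\la+\de$, so $f(\la_j(\bk))=1=s_j$. In the remaining case
$g(\la_j(\bk))=1$. Summing over $j$, we obtain
\[
|\tr f(H(\bk))-s|\le M(\la,\de)+\tr g(H(\bk)).
\]
The lemma follows by integration over $\CO^\dagger$, since
$\int_{\CO^\dagger}e^{i\lu\bga,\bk\ru}s\,d\bk=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The Fourier transform of a ball is given by a Bessel function, whose classical asymptotics
(see \cite[Chapter IV]{SW}) yield, for non-zero $\bga\in\Ga$,
\begin{align*}
\int_{B(\rho)}e^{i\lu\bga,\bxi\ru}\,d\bxi
&=\Bigl(\frac{2\pi\rho}{|\bga|}\Bigr)^{d/2}J_{d/2}(\rho|\bga|)\\
&=2(2\pi\rho)^{\frac{d-1}2}|\bga|^{-\frac{d+1}2}\bigl(\sin(\rho|\bga|-\phi)+O(\rho^{-1})\bigr).
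\end{align*}
Take $\bga$ from Lemma \ref{period} with $\sigma=2\ep/(d+1)$. Then the absolute value of this
integral is $\gg\rho^{\frac{d-1}2-\ep}$. Corollary \ref{coefficients} and Lemma \ref{overlap}
now imply
\[
\rho^{\frac{d-1}2-\ep}\ll M(\la,\de)+\de\rho^{d-2}+\rho^{\frac d2-1+\sigma}.
\]
Since $\sigma+\ep\le5/12<1/2$, the last term is of lower order than the left-hand side. Hence
there is $Z>0$ such that
\[
M(\la,\de)+\de\rho^{d-2}\ge2Z\rho^{\frac{d-1}2-\ep}
\]
for all large $\rho$ and all $\de\in[\rho^{-d},\rho]$. The value $\de=Z\rho^{\frac{3-d}2-\ep}$ lies
in this range when $\rho$ is large, and for it we get $M(\la,\de)\ge Z\rho^{\frac{d-1}2-\ep}$.
\end{proof}

\begin{rem}
The assumption $d\ge2$ is needed only in Lemma \ref{period}. For $d=1$ that lemma fails when
$2\rho\in\Gd$, and it is near these values of $\rho$ that the gaps of the Hill operator lie.
\end{rem}

\end{document}
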